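\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsthm,amsmath,a4wide}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newcommand{\N}{\mathbb N}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}\newcommand{\T}{\mathbb T}\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbf P}\newcommand{\M}{\mathfrak M}\newcommand{\Si}{\mathfrak S}
\newcommand{\cQ}{\mathcal Q}\newcommand{\cZ}{\mathcal Z}\newcommand{\cD}{\mathcal D}

\begin{document}
\title{A density version of Lagrange's four-square theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that if a set of squares has relative lower density greater than $5/6$, then every sufficiently large integer not divisible by $8$ is a sum of four of its elements. Neither the number of summands nor the density can be lowered. The restriction estimate used in earlier density theorems is false for four summands. We replace it by an averaging argument over rational rotations, which gives a transference principle for Lagrange's equation with arbitrary bounded weights.
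\end{abstract}

\section{Introduction}

\subsection{Statements of results}

How many summands does a dense set of squares need in order to represent the large integers? Let $\N^{(k)}$ be the set of positive $k$th powers. For $A\subseteq\N^{(k)}$, let $sA$ be the set of sums of $s$ elements of $A$, and put
\[
\underline\delta(A):=\liminf_{M\to\infty}\frac{|A\cap[1,M]|}{|\N^{(k)}\cap[1,M]|}.
\]
Salmensuu \cite{Sal} proved that $O(k^2)$ summands suffice when $\underline\delta(A)$ exceeds an explicit threshold. For $k=2$ his theorem needs $s\ge44$ and $\underline\delta(A)>0.92\ldots$. Lim \cite{Lim} studied quadratic density problems with five or more summands. Very recently Zhao \cite{Zhao} showed that if $A\subseteq\N^{(2)}$ and $\underline\delta(A)>5/6$, then $5A$ contains all large integers, and that $5/6$ is sharp.

These works rest on Green's transference principle \cite{Green}. For $s$ summands it requires an $L^q$ restriction estimate with some $q<s$. For the squares such an estimate is false when $q\le4$, so the method stops one summand short of Lagrange's theorem. Our main result closes this gap, with no loss in the density. Let $r_s(n)$ be the number of $x\in\Z^s$ with $x_1^2+\dots+x_s^2=n$.

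\begin{Theorem}\label{main}
Let $A\subseteq\N^{(2)}$ satisfy $\underline\delta(A)>5/6$. Then every sufficiently large $n$ with $8\nmid n$ lies in $4A$. For $n\equiv2\pmod4$ it is enough that $\underline\delta(A)>3/4$. In both cases the number of representations is $\gg_A r_4(n)$.
\end{Theorem}

Both thresholds are sharp. If $n\equiv5\pmod{12}$ and $n=x_1^2+\dots+x_4^2$, then three of the $x_i$ are even and two are multiples of $3$. Hence $n\notin4A$ for $A=\{x^2:6\nmid x\}$, which is also Zhao's extremal set. If $n\equiv6\pmod8$, then $n\notin 4A$ for $A=\{x^2:x\not\equiv2\pmod4\}$. A $2$-adic condition on $n$ is unavoidable for any threshold below $1$, since $2^{2j+1}\mid n$ forces $2^j\mid x_i$ for all $i$. Zhao's five-square theorem follows from Theorem \ref{main} on subtracting from $n$ a fixed element of $A$ of the opposite parity.

Theorem \ref{main} comes from a counting result that applies at every density. It says that the weighted number of representations is governed by the exponential sums of the circle method, although that method cannot prove this.

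\begin{Theorem}\label{count}
For every $\epsilon>0$ there is $\eta>0$ with the following property. Let $n>1/\eta$ with $8\nmid n$, and let $f_1,\dots,f_4:\Z\to\mathbb C$ be bounded by $1$. If
\[
\sup_{\alpha\in\R}\Big|\sum_{|x|\le\sqrt n}f_1(x)e(\alpha x^2)\Big|\le\eta\sqrt n,
\quad\text{then}\quad
\Big|\sum_{x_1^2+\dots+x_4^2=n}f_1(x_1)\cdots f_4(x_4)\Big|\le\epsilon\, r_4(n).
\]
\end{Theorem}

Applying this to each variable in turn gives an asymptotic formula.

\begin{Corollary}
Let $B\subseteq\N$ and $\delta>0$ satisfy $\sup_\alpha|\sum_{x\le M}(1_B(x)-\delta)e(\alpha x^2)|=o(M)$. Then, for $8\nmid n$, the equation $x_1^2+\dots+x_4^2=n$ has $(\delta^4/16+o(1))r_4(n)$ solutions in $B^4$.
\end{Corollary}

\subsection{Outline of the proof of Theorem \ref{main}}

Put $z=x_1+ix_2$. If a Gaussian prime $\varpi$ divides $z$, then replacing $z$ by $z\bar\varpi/\varpi$ gives another solution of Lagrange's equation with the same $x_3,x_4$. We average over many $\varpi$ and apply the Cauchy--Schwarz inequality (Section \ref{srot}). This step is modelled on the Daboussi--K\'atai criterion \cite{Katai} and its use over $\Z[i]$ by Frantzikinakis and Host \cite{FH}. It leaves a correlation along four linear forms, weighted by the unbounded function $r_2(n-|z|^2)$. We remove the weight with a pseudorandom majorant (Section \ref{spseudo}).

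The unweighted correlation is controlled by the Gowers $U^3$ norm, and so by bracket quadratic phases. Genuine bracket phases can survive a single rotation, but their contribution tends to zero as the height of the rotation grows (Section \ref{smix}). Only ordinary quadratic phases remain, and the problem transfers to a compact space (Section \ref{strans}). We solve the resulting local problem in Section \ref{slocal}.

\medskip\noindent\textbf{Remark.} The rotations are special to squares, and we prove nothing new for $k\ge3$. The proof uses compactness and gives no explicit bound for $\eta$ or for the point from which Theorem \ref{main} holds.

\section{Notation}

The letters $\ell,p$ denote primes, and $\chi$ is the non-principal character modulo $4$. We write $e(t)=e^{2\pi it}$, $\{t\}=t-\lfloor t\rfloor$, $\T=\R/\Z$ and $\widehat\Z=\prod_\ell\Z_\ell$, where $\Z_\ell$ is the ring of $\ell$-adic integers. Averages are denoted by $\E$. Implied constants are absolute unless indicated. We always assume $8\nmid n$, and put
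\[
N=\sqrt n,\qquad I=\Z\cap[-N,N],\qquad X=\{x\in\Z^4:x\cdot x=n\},\qquad \Si=\prod_{\ell\mid n}(1+1/\ell),
\]
\[
\Lambda(f_1,\dots,f_4)=\E_{x\in X}f_1(x_1)\cdots f_4(x_4).
\]
Jacobi's formula gives $r_4(n)\gg n\Si$.

Let $\varrho_{s,\ell}$ be the density of $y\cdot y$ for Haar random $y\in\Z_\ell^s$. For $m\in\Z_\ell$ (with $8\nmid m$ if $\ell=2$), let $\sigma_{m,\ell}$ be the probability measure on the quadric $y\cdot y=m$ in $\Z_\ell^4$ proportional to $|dy_1dy_2dy_3/2y_4|_\ell$. It is invariant under $O_4(\Z_\ell)$ and weakly continuous in $m$. Let $\sigma_\infty$ be the uniform probability measure on $S^3$. We use the following consequence of Kloosterman's method, in the uniform version of Malyshev \cite[Chapter III]{Mal}.

\begin{Lemma}\label{kloo}
There is an absolute constant $C_0$ such that, for $q\in\N$ and $b\in\Z^4$,
\[
\E_{x\in X}1_{x\equiv b\ (\mathrm{mod}\ q)}=\Big(\prod_\ell\sigma_{n,\ell}\Big)(b+q\widehat\Z^4)+O(q^{C_0}n^{-1/C_0}).
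\]
For fixed $q$ and continuous $F$ on $S^3$, inserting the weight $F(x/N)$ multiplies the main term by $\int F\,d\sigma_\infty$, with an error $o(1)$ as $n\to\infty$.
\end{Lemma}

We prove both theorems by taking the ultraproduct of a sequence of counterexamples. \emph{From now on $n$ is an unbounded hyperinteger with $8\nmid n$.} Let $\mu$ and $\PP$ be the Loeb probability measures on $I$ and $X$. Elements of $L^\infty(\mu)$ are represented by bounded internal functions, and we suppress standard parts. The frequencies $\alpha,\beta,\gamma,\theta_i$ are hyperreal. The parameters $\epsilon,w,J,\rho$ are standard.

Write $\sigma_\ell$ for $\sigma_{m,\ell}$, where $m$ is the image of $n$ in $\Z_\ell$. By Lemma \ref{kloo},
\begin{equation}\label{law}
(x/N,x)\in S^3\times\widehat\Z^4\quad\text{has law}\quad\sigma_\infty\times\textstyle\prod_\ell\sigma_\ell\quad\text{under }\PP.
\end{equation}
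Let $\M_d$ be the $\Q$-vector space of hyperreals $a/q+\tau/N^d$, with $a$ a hyperinteger, $q\in\N$ standard and $\tau$ bounded. Weyl's estimates give
\begin{equation}\label{weyl}
\int e(\alpha x^2+\beta x)\,d\mu=0\quad\text{unless }\alpha\in\M_2\text{ and }\beta\in\M_1.
\end{equation}

\section{Transference principle}\label{strans}

In this section we deduce the transference lemma from two propositions, which are proved in Sections \ref{srot} and \ref{smix}.

\subsection{Key lemmas}

Let $\mathcal R$ be the set of $\rho=a+bi$ with $a,b$ non-zero coprime integers of opposite parity. Put $\cD_\rho=\{z\in\Z[i]:|\rho z|\le N\}$. For bounded $f,g$ on $I$, define
\[
C_\rho(f,g)=\E_{z\in\cD_\rho}f(\Re\rho z)\,g(\Im\rho z)\,\overline{f(\Re\bar\rho z)\,g(\Im\bar\rho z)}.
\]

\begin{Definition}
The pair $(f,g)$ is \emph{mixing} if $C_\rho(f,g)\to0$ as $|\rho|\to\infty$ through $\mathcal R$.
\end{Definition}

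\begin{Proposition}[Rotation estimate]\label{rot}
Let $f_1,\dots,f_4$ be bounded and let $(f_1,f_2)$ be mixing. Then $\Lambda(f_1,\dots,f_4)=0$ and $\E_{z\in\cD_1}f_1(\Re z)f_2(\Im z)=0$.
\end{Proposition}

We call $e(\alpha x^2+\beta x)$ a \emph{quadratic phase}, and write $[\alpha,\beta]$ for the function $e(\alpha x\lfloor\beta x\rfloor)$. A \emph{reduced bracket} is a product $\prod_{i<l}[\theta_l,\theta_i]^{c_{il}}$, where $\theta_1,\dots,\theta_r$ are linearly independent over $\Q$ modulo $\M_1$, and the $c_{il}$ are standard integers, not all zero.

\begin{Proposition}[Mixing]\label{mix}
Let $f,g$ be bounded. The pair $(f,g)$ is mixing in each of the following cases:
\begin{enumerate}
\item[(a)] $\|f\|_{U^3(I)}=0$;
\item[(b)] $f$ is a reduced bracket times a quadratic phase;
\item[(c)] $f=e(\alpha_1x^2+\beta_1x)$ and $g=e(\alpha_2x^2+\beta_2x)$, with $(\alpha_1-\alpha_2,\beta_1,\beta_2)\notin\M_2\times\M_1\times\M_1$.
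\end{enumerate}
\end{Proposition}

\subsection{Bracket phases}

Let $\cQ$ be the $\sigma$-algebra on $I$ generated by the quadratic phases, and $\cZ$ the one generated by $\cQ$ and all $[\alpha,\beta]$. We work modulo null sets. Each function $\{\beta x+\gamma\}$ is $\cQ$-measurable. For $\beta\notin\M_1$ this holds because $\beta x$ is equidistributed modulo $1$. For $\beta\in\M_1$ the function is piecewise linear in $x/N$, with finitely many pieces, on each class to a standard modulus.

The next lemma is standard bracket calculus; compare \cite{GTZ}.

\begin{Lemma}\label{normal}
A finite product of functions $[\alpha,\beta]$ is either $\cQ$-measurable or a unimodular $\cQ$-measurable function times a reduced bracket.
\end{Lemma}

\begin{proof}
Write $\sim$ for equality up to a unimodular $\cQ$-measurable factor. Clearly $[\alpha+\alpha',\beta]=[\alpha,\beta][\alpha',\beta]$. Also $[\alpha,\beta+\beta']\sim[\alpha,\beta][\alpha,\beta']$, since the carry $\{\beta x\}+\{\beta'x\}-\{(\beta+\beta')x\}\in\{0,1\}$ is $\cQ$-measurable. Next,
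\begin{equation}\label{sym}
[\alpha,\beta][\beta,\alpha]=e(\alpha\beta x^2-\{\alpha x\}\{\beta x\})\sim1,
\end{equation}
and hence $[\alpha,\alpha]\sim[\alpha/2,\alpha/2]^4\sim1$. Finally $[\alpha,\beta]\sim1$ for $\alpha\in\M_1$, because
\[
[a/q,\beta]\sim[a,\beta/q]=1,\qquad[\tau/N,\beta]=e\big(\tau\beta x^2/N-\tau(x/N)\{\beta x\}\big)\sim1.
\]
Thus $[\cdot,\cdot]$ is, up to $\sim$, an alternating bi-additive map on the hyperreals modulo $\M_1$. Expand the given product in a basis $\theta_1,\dots,\theta_r$ of the free abelian group generated by its frequencies modulo $\M_1$.
\end{proof}

The inverse theorem of Green and Tao \cite[Section 10]{GT08} says that a bounded function with non-zero $U^3$ norm correlates with a finite product of functions $e(\alpha\{\beta x+\gamma\}\{\beta'x+\gamma'\})$ and $e(\alpha\{\beta x+\gamma\})$. These are $\cZ$-measurable, as one sees by splitting $\alpha$ into its integer and fractional parts and expanding as in (\ref{sym}). So, for $f\in L^\infty(\mu)$,
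\begin{equation}\label{inv}
\E(f\mid\cZ)=0\quad\Longrightarrow\quad\|f\|_{U^3(I)}=0.
\end{equation}

\subsection{Transference}

Fix a $\Q$-linear complement $V$ of $\M_2$ in the hyperreals. For a countable subgroup $\Gamma\subseteq V$, let $K$ be its compact dual group, written additively. For a hyperinteger $m$, let $\iota(m)\in K$ be the character $\alpha\mapsto e(\alpha m)$. Define
\[
\Omega=[-1,1]\times\widehat\Z\times K,\qquad\Phi:I\to\Omega,\quad\Phi(x)=(x/N,\,x,\,\iota(x^2)).
\]
By (\ref{weyl}), $\Phi$ sends $\mu$ to the product $\lambda$ of the uniform probability measures. Let $\sigma_K$ be the uniform probability measure on the coset $\{t\in K^4:t_1+\dots+t_4=\iota(n)\}$, and put $\sigma=\sigma_\infty\times\prod_\ell\sigma_\ell\times\sigma_K$, a measure on $\Omega^4$.

\begin{Proposition}[Transference lemma]\label{trans}
For bounded $f_1,\dots,f_4$ on $I$ there is a countable $\Gamma$ such that
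\[
\Lambda(f_1,\dots,f_4)=\int_{\Omega^4}g_1\otimes\dots\otimes g_4\,d\sigma,\qquad\text{where }g_i\circ\Phi=\E(f_i\mid\Phi).
\]
\end{Proposition}

\begin{proof}
By Propositions \ref{rot} and \ref{mix}(a), $\Lambda$ vanishes if one argument is zero almost everywhere. By saturation, the law of each coordinate under $\PP$ is therefore absolutely continuous with respect to $\mu$. So $\Lambda$ is a symmetric multilinear form on $L^\infty(\mu)$, weak-$*$ continuous in each variable. Recall also that the span of a group of unimodular functions is weak-$*$ dense in $L^\infty$ of the $\sigma$-algebra it generates.

Let $\phi$ be a reduced bracket. For every quadratic phase $q$, Propositions \ref{rot} and \ref{mix}(b) give
\[
\Lambda(\phi q,f_2,f_3,f_4)=0,\qquad\int\phi q\sqrt{1-x^2/n}\,d\mu=0,
\]
the second by using the pair $(\phi q,1)$. Both identities extend to all $q\in L^\infty(\cQ)$, and the second shows that $\E(\phi\mid\cQ)=0$. By Lemma \ref{normal}, the functional $f\mapsto\Lambda(f-\E(f\mid\cQ),f_2,f_3,f_4)$ thus vanishes on a group generating $\cZ$, and hence on $L^\infty(\cZ)$. By (\ref{inv}) and Proposition \ref{mix}(a), it also vanishes when $\E(f\mid\cZ)=0$. It is therefore zero, and we may replace each $f_i$ by $\E(f_i\mid\cQ)$.

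Now take quadratic phases $q_i=e(\alpha_ix^2+\beta_ix)$. By Proposition \ref{mix}(c),
\begin{equation}\label{phases}
\Lambda(q_1,\dots,q_4)=0\quad\text{unless }\beta_i\in\M_1\text{ and }\alpha_i-\alpha_j\in\M_2\text{ for all }i,j.
\end{equation}
Let $\cQ_0$ be generated by the quadratic phases with $\beta\in\M_1$. The other quadratic phases are orthogonal to $L^2(\cQ_0)$ by (\ref{weyl}). The same density argument now lets us replace each $f_i$ by $\E(f_i\mid\cQ_0)$. These four functions depend on only countably many phases, so they equal $\E(f_i\mid\Phi)$ for a suitable $\Gamma$.

It remains to check that $(\Phi(x_1),\dots,\Phi(x_4))$ has law $\sigma$ under $\PP$. It suffices to test against $\prod_i q_i(x_i)$ with $\alpha_i\in\Gamma$ and $\beta_i\in\M_1$. If the $\alpha_i$ are not all equal, both integrals vanish, by (\ref{phases}). If they all equal $\alpha$, the quadratic part is the constant $e(\alpha n)$, and the integrals agree by (\ref{law}).
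\end{proof}

\section{Proof of the main theorem}

Let $\lambda'$ be the measure on $\Omega$ with density $\frac4\pi\sqrt{1-u^2}$ with respect to $\lambda$, where $u$ is the real coordinate. This is the density of one coordinate under $\sigma_\infty$. Put $M=1$ if $n\equiv2\pmod4$, and $M=3/2$ otherwise. We prove the following in Section \ref{slocal}.

\begin{Proposition}[Local problem]\label{local}
If $C\subseteq\Omega$ is a Borel set with $\lambda'(C)<1/(4M)$, then $\sigma((\Omega\setminus C)^4)>0$.
\end{Proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Let $f(x)=1_A(x^2)$ and $\delta=\underline\delta(A)$. If the theorem fails, there is an unbounded $n$ with $8\nmid n$, $\delta>1-1/(4M)$ and $\Lambda(f,f,f,f)=0$. Let $g:\Omega\to[0,1]$ be given by Proposition \ref{trans}, and let $C=\{g=0\}$. For standard $0<U\le1$,
\[
\lambda(C\cap\{|u|\le U\})\le\int_{|x|\le UN}(1-f)\,d\mu\le(1-\delta)U.
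\]
Since $\sqrt{1-u^2}$ decreases with $|u|$, the measure $\lambda'$ is a mixture of the normalized restrictions of $\lambda$ to the sets $\{|u|\le U\}$. Hence $\lambda'(C)\le1-\delta<1/(4M)$. Proposition \ref{local} gives $\Lambda(f,f,f,f)=\int g^{\otimes4}d\sigma>0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{count}]
If the theorem fails, we obtain bounded $f_i$ with $\Lambda(f_1,\dots,f_4)\ne0$ and $\int f_1e(\alpha x^2)d\mu=0$ for all $\alpha$. Apply Proposition \ref{trans}. Taking $\alpha\in\M_2+\Gamma$ shows that $g_1(u,y,t)$ is orthogonal to every continuous function of $(u^2,y^2,t)$. So $g_1$ averages to zero over the compact group that changes the signs of $u$ and of each component $y_\ell$ independently. This group, acting on the first factor of $\Omega^4$, preserves $\sigma$. Hence $\Lambda(f_1,\dots,f_4)=0$, a contradiction.
\end{proof}

\section{Local problem}\label{slocal}

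In this section we prove Proposition \ref{local}. We use a union bound at every place except $3$, where a finer argument is needed. At each prime $\ell$, we write $m$ for the image of $n$ in $\Z_\ell$.

\subsection{Primes other than 3}

Under $\sigma_\ell$, each coordinate has density $h_\ell(y)=\varrho_{3,\ell}(m-y^2)/\varrho_{4,\ell}(m)$.

\begin{Lemma}\label{dens}
For odd $\ell$ we have $|\varrho_{3,\ell}-1|\le1/\ell$ and $|\varrho_{4,\ell}-1|\le1/\ell$, so that $h_\ell=1+O(1/\ell)$. Moreover $h_2\le M$.
\end{Lemma}

\begin{proof}
Let $\ell$ be odd. By Hensel's lemma, $\varrho_{3,\ell}(v)=1+(\frac{-v}{\ell})/\ell$ if $\ell\nmid v$, and $\varrho_{3,\ell}(v)=1-\ell^{-2}+\ell^{-1}\varrho_{3,\ell}(v/\ell^2)$ if $\ell\mid v$. The last term is absent unless $\ell^2\mid v$. Induction gives the first bound, and $\varrho_{4,\ell}$ is an average of values of $\varrho_{3,\ell}$.

For $\ell=2$, the square of a random odd element is uniform on $1+8\Z_2$. Sorting by the number of odd coordinates gives $\varrho_{3,2}(v)=3/2$ for $v\equiv1,2\pmod4$, $\varrho_{3,2}(v)\le1$ for $v\equiv3\pmod4$, and $\varrho_{3,2}(4v)=\varrho_{3,2}(v)/2$. In the same way $\varrho_{4,2}(m)$ equals $1$, $3/2$ or $3/4$ according as $m$ is odd, $2$ modulo $4$, or $4$ modulo $8$. In the last case $m-y^2\equiv0,3\pmod4$. So $h_2$ is at most $3/2$, $1$ and $4/3$ respectively.
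\end{proof}

The use of lines in the next lemma is taken from Zhao \cite{Zhao}.

\begin{Lemma}\label{lines}
For $\ell\ge5$ there is a probability measure $\tau_\ell$, absolutely continuous with respect to $\sigma_\ell$, under which each coordinate is uniform on $\Z_\ell$.
\end{Lemma}

\begin{proof}
The congruence $v\cdot v\equiv0\pmod\ell$ has $\ell^3+\ell^2-\ell>4\ell^2$ solutions, of which at most $4\ell^2$ have a zero coordinate. So there is $v\in(\Z_\ell^\times)^4$ with $v\cdot v=0$. The quadratic module $\Z_\ell^4$ is an orthogonal sum of two hyperbolic planes, the first containing $v$. Choose $y$ in the second with $y\cdot y=m$. Then the line $y+\Z_\ell v$ lies on the quadric.

Let $\tau_\ell$ be the law of $g(y+tv)$, where $t\in\Z_\ell$ and $g\in G=\{g\in SO_4(\Z_\ell):g\equiv1\pmod\ell\}$ are independent and uniform. For fixed $g$ the vector $gv$ has unit entries, so each coordinate is uniform. For fixed $t$ with $y+tv\neq0$, the $G$-orbit of $y+tv$ is open in the quadric. Its invariant probability measure is the normalized restriction of $\sigma_\ell$, which gives absolute continuity.
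\end{proof}

\subsection{The prime 3}

\begin{Lemma}\label{three}
Let $C_1,\dots,C_4\subseteq\Z_3$ have Haar measures with sum less than $1$. Then $\sigma_3(\prod_i(\Z_3\setminus C_i))>0$.
\end{Lemma}

\begin{proof}
Let $u_i$ and $z_i$ be the proportions of $\Z_3^\times$ and of $3\Z_3$ covered by $C_i$. Then $\sum_i(2u_i+z_i)<3$. We may assume $u_1\le\dots\le u_4$. Since $\sum u_i<3/2$, we have $u_1+u_2<1$ and $u_3<1$.

Condition $\sigma_3$ on the set $S$ of positions of the unit coordinates. Every non-empty $S$ with $|S|\equiv m\pmod3$ has positive probability. For each $j\in S$, the three coordinates other than $y_j$ are then independent and uniform in their classes $\Z_3^\times$ or $3\Z_3$. Call $S$ \emph{good} if
\begin{itemize}
\item $u_i<1$ for all $i\in S$, and $z_i<1$ for all $i\notin S$;
\item $u_i+u_j<1$ for some distinct $i,j\in S$.
\end{itemize}
A good $S$ proves the lemma. Indeed, the two coordinates other than $y_i,y_j$ avoid their sets with positive probability. Given those two, $y_i$ and $y_j$ avoid theirs with probability at least $1-u_i-u_j$.

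Suppose that some $z_i=1$. This happens for at most two indices, and it forces $\sum u_i<1$. So any $S$ containing those indices, with $|S|\in\{2,3,4\}$ and $|S|\equiv m\pmod 3$, is good.

Now suppose that all $z_i<1$. Then $\{1,2\}$ and $\{1,2,3\}$ are good, and so is $\{1,2,3,4\}$ unless $u_4=1$. This leaves the case $m\equiv1\pmod3$, $u_4=1$, in which $6u_1+z_2+z_3+z_4<1$. Take $S=\{1\}$. Then $y_1^2=m-9v$, where $v$ has density $\varrho_{3,3}\le4/3$. Thus $y_1$ has density at most $4$ with respect to the uniform measure on $\Z_3^\times$. The probability that $y_i\in C_i$ for some $i$ is at most $4u_1+z_2+z_3+z_4<1$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Proposition \ref{local}]
Write $\Omega=\Z_3\times\Omega'$ and $\sigma=\sigma_3\times\sigma'$. For $\zeta\in\Omega'$, let $c(\zeta)$ be the Haar measure of $\{y\in\Z_3:(y,\zeta)\in C\}$. Obtain $\tau$ from $\sigma'$ by replacing $\sigma_\ell$ with $\tau_\ell$ for $5\le\ell\le w$. Then $\tau$ is absolutely continuous with respect to $\sigma'$. Each $h_\ell$ has mean $1$, so Lemma \ref{dens} gives
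\[
\Big\|\prod_{\ell>w}h_\ell-1\Big\|_2^2=\prod_{\ell>w}(1+O(\ell^{-2}))-1\ll1/w.
\]
The coordinates of $\sigma_K$ are uniform. Hence, by Lemmas \ref{dens} and \ref{lines},
\[
\int\big(c(\zeta_1)+\dots+c(\zeta_4)\big)\,d\tau\le4M\lambda'(C)+O(w^{-1/2})<1
\]
for large $w$. So $\sum c(\zeta_i)<1$ on a set of positive $\sigma'$-measure. Lemma \ref{three} and Fubini's theorem complete the proof.
\end{proof}

\section{Pseudorandomness condition}\label{spseudo}

In this section we majorize $r_2$ outside a small exceptional set. The weight resembles that of Matthiesen \cite{Mat}, and we compute its correlations by the method of \cite[Appendix D]{GT10}.

Let $w$ be large, and let $R=N^{c_0}$ for a small absolute constant $c_0\le1/200$. Fix a smooth $\psi:\R\to[0,1]$, supported in $[-1,1]$ and equal to $1$ on $[0,1/2]$. For $j=1,3$ and any integer $m$, put
\[
\Sigma_j(m)=\sum_{d\mid m}\chi(d)\,\psi\Big(\frac{\log d}{\log R}\Big),
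\]
where $d$ runs over the squarefree products of primes $\ell\equiv j\pmod4$ with $w<\ell\le R$. Define $\nu=\Sigma_1\Sigma_3^2/\Si$. Then $0\le\nu\le R^3$.

\subsection{The majorant}

\begin{Lemma}\label{major}
There is an internal set $\mathcal E$ with $\PP(x_3^2+x_4^2\in\mathcal E)\ll\log\log w/\log w$, such that $r_2(m)\ll w^{1/100}\,\Si\,\nu(m)$ for all $m\in[0,n]\setminus\mathcal E$.
\end{Lemma}

\begin{proof}
For odd $\ell$ we have $\varrho_{2,\ell}(m)\ll1+v_\ell(m)$, where $v_\ell$ is the valuation. By Lemmas \ref{kloo} and \ref{dens}, for $\ell^j\le R^2$ the proportion of $x\in X$ with $\ell^j\mid x_3^2+x_4^2$ is
\begin{equation}\label{div}
\ll\int_{\ell^j\Z_\ell}\varrho_{2,\ell}(m)\varrho_{2,\ell}(n-m)\,dm+\ell^{j(C_0+4)}n^{-1/C_0}\ll j^2\ell^{-j},
\end{equation}
provided that $c_0$ is small enough. Put $J=(\log w)/200$ and $Y=n^{1/J}\le R$. Let $\mathcal E$ consist of the $m$ satisfying at least one of the following:
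\begin{enumerate}
\item[(i)] $\ell^2\mid m$ for some $w<\ell\le R$;
\item[(ii)] the product of the primes in $(w,Y]$ dividing $m$ exceeds $R^{1/2}$;
\item[(iii)] $\sum_{2<\ell\le w}v_\ell(m)>J$.
\end{enumerate}
By (\ref{div}) and Markov's inequality, these events have probabilities $O(1/w)$, $O(1/J)$ and $O(\log\log w/J)$.

Suppose $m\notin\mathcal E$ and $r_2(m)>0$. By (i), no prime $\ell\equiv3\pmod4$ in $(w,R]$ divides $m$, so $\Sigma_3(m)=1$. If $t$ primes in $(w,Y]$ divide $m$, then $\Sigma_1(m)\ge2^t$ by (ii). At most $2J$ other odd primes divide $m$, counted with multiplicity. Hence $r_2(m)\le4\cdot2^{t+2J}\ll w^{1/100}\Sigma_1(m)$.
\end{proof}

\subsection{Correlations}

\begin{Lemma}\label{pseudo}
Let $\rho\in\Z[i]$, and suppose that $D=|\rho|^2$ is a product of at most two distinct primes larger than $w$. There is $\kappa=\kappa(D,w)\ll1$ such that, for all $g_1,\dots,g_4$ bounded by $1$,
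\[
\E_{z\in\cD_\rho}\big(\nu(n-D|z|^2)-\kappa\big)\,g_1(\Re\rho z)g_2(\Im\rho z)g_3(\Re\bar\rho z)g_4(\Im\bar\rho z)\ll w^{-1/16}.
\]
\end{Lemma}

\begin{proof}
The four linear forms vanish on $e_1=i\bar\rho$, $e_2=\bar\rho$, $e_3=i\rho$ and $e_4=\rho$ respectively. Replace $z$ by $z+\sum_j h_je_j$ and average over $1\le h_j\le N^{1/2}$. The error $O_\rho(R^3N^{-1/2})$ is infinitesimal. The factor $g_j$ does not depend on $h_j$. So four applications of the Cauchy--Schwarz inequality bound the sixteenth power of our average by
\[
\E_{z,h^{(0)},h^{(1)}}\prod_{\omega\in\{0,1\}^4}(\nu(m_\omega)-\kappa),\qquad m_\omega=n-D\Big|z+\sum_jh_j^{(\omega_j)}e_j\Big|^2.
\]
It is therefore enough to prove that
\begin{equation}\label{lfc}
\E\prod_{\omega\in T}\nu(m_\omega)=\kappa^{|T|}+O(1/w)\qquad\text{for all }T\subseteq\{0,1\}^4.
\end{equation}
The product expands into at most $R^{48}$ congruence conditions, each with modulus at most $R^{48}$. With an infinitesimal error $O_\rho(R^{96}N^{-1/2})$, we may thus treat $(z,h^{(0)},h^{(1)})$ as uniform on $\widehat\Z^{10}$.

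Write $\psi(u)=\int\varphi(t)e^{-(1+it)u}dt$ with $\varphi$ a Schwartz function. Then
\[
\Si\,\nu(m)=\int_{\R^3}\prod_{w<\ell\le R}\big(1+a_\ell(\mathbf t)1_{\ell\mid m}\big)\,\varphi^{\otimes3}(\mathbf t)\,d\mathbf t.
\]
Here, with $s_j=(1+it_j)/\log R$, we have $a_\ell=\ell^{-s_1}$ if $\ell\equiv1\pmod4$, and $a_\ell=(1-\ell^{-s_2})(1-\ell^{-s_3})-1$ if $\ell\equiv3\pmod4$. In both cases
\[
a_\ell(\mathbf t)=\chi(\ell)+O\big(\min(1,(1+|\mathbf t|)\log\ell/\log R)\big).
\]
Let $\vartheta_\ell$ be the probability that $\ell\mid m_\omega$; it does not depend on $\omega$. For the at most two primes $\ell\mid D$ it is $0$ or $1$. For the others, counting points on a conic gives $\vartheta_\ell=(1+\chi(\ell)1_{\ell\mid n})/\ell+O(\ell^{-2})$. By Mertens' estimates and the convergence of $\sum\chi(\ell)/\ell$,
\begin{equation}\label{euler}
\Pi(\mathbf t):=\prod_{w<\ell\le R}(1+a_\ell(\mathbf t)\vartheta_\ell)\ll(1+|\mathbf t|)^{O(1)}\,\Si.
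\end{equation}
So $\kappa:=\Si^{-1}\int\Pi\,\varphi^{\otimes3}$ is $O(1)$.

Let $\ell\nmid D$, and suppose $\omega_j\ne\omega_j'$. Then $m_{\omega'}$ is a quadratic polynomial in $h_j^{(\omega'_j)}$ with leading coefficient $-D^2$, while $m_\omega$ does not involve this variable. Hence $\ell$ divides both with probability $O(\ell^{-2})$. It follows that
\[
\E\prod_{\omega\in T}\big(1+a_\ell(\mathbf t_\omega)1_{\ell\mid m_\omega}\big)=(1+O(\ell^{-2}))\prod_{\omega\in T}\big(1+a_\ell(\mathbf t_\omega)\vartheta_\ell\big).
\]
For $\ell\mid D$ this holds with no error. The product over $\ell$ is $(1+O(1/w))\prod_\omega\Pi(\mathbf t_\omega)$. Integrating and using (\ref{euler}) gives (\ref{lfc}).
\end{proof}

\section{Rotation estimate}\label{srot}

In this section we prove Proposition \ref{rot}. We may assume $|f_i|\le1$. Put $F(z)=f_1(\Re z)f_2(\Im z)$, and let $w$ be large. Since $(f_1,f_2)$ is mixing, we can choose a finite set $\mathcal P$ of standard primes $p\equiv1\pmod4$, all larger than $w$, such that
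\[
L:=\sum_{p\in\mathcal P}\frac1p\ge w,\qquad|C_\rho(f_1,f_2)|\le\frac1w\quad\text{for }\rho\in\mathcal R,\ |\rho|\ge\min\mathcal P.
\]
Factor $p=\varpi_p\bar\varpi_p$, and let $d(z)$ be the number of $p\in\mathcal P$ with $\bar\varpi_p\mid z$.

By (\ref{law}), the events $\bar\varpi_p\mid x_1+ix_2$ are independent under $\PP$. Each has probability $\gg1/p$, since it contains at least $(p-1)^2$ non-singular solutions modulo $p$. So $d(x_1+ix_2)$ has mean $L'\gg L$ and variance at most $L'$. Define
\[
B(m)=1_{n-m\notin\mathcal E}\sum_{x_3^2+x_4^2=n-m}f_3(x_3)f_4(x_4).
\]
By Lemma \ref{major} and the variance bound,
\begin{equation}\label{tk}
\Lambda(f_1,\dots,f_4)=\frac1{L'r_4(n)}\sum_{z\in\cD_1}d(z)F(z)B(|z|^2)+O\Big(\frac{\log\log w}{\log w}\Big).
\end{equation}
The substitution $\bar\varpi_pz'\mapsto\varpi_pz'$ preserves the norm. Hence the sum in (\ref{tk}) equals
\[
\sum_{z\in\cD_1}B(|z|^2)S(z),\qquad\text{where}\quad S(z)=\sum_{p\in\mathcal P,\ \varpi_p\mid z}F(z\bar\varpi_p/\varpi_p).
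\]
We have $|B(m)|\ll w^{1/100}\Si\,\nu(n-m)$ and $r_4(n)\gg n\Si$. Lemma \ref{pseudo} with $\rho=1$ gives $\E_{z\in\cD_1}\nu(n-|z|^2)\ll1$. By the Cauchy--Schwarz inequality, the main term of (\ref{tk}) is therefore
\begin{equation}\label{cs}
\ll w^{1/100}L^{-1}\big(\E_{z\in\cD_1}\nu(n-|z|^2)|S(z)|^2\big)^{1/2}.
\end{equation}

Expand the square as a sum over $p,p'\in\mathcal P$. A term with $p=p'$ is $O(1/p)$, by Lemma \ref{pseudo} with $\rho=\varpi_p$. If $p\ne p'$, write $z=\varpi_p\varpi_{p'}z'$ and $\rho=\bar\varpi_p\varpi_{p'}\in\mathcal R$. By Lemma \ref{pseudo}, the term is
\[
\frac1{pp'}\E_{z'\in\cD_\rho}\nu(n-pp'|z'|^2)F(\rho z')\overline{F(\bar\rho z')}
=\frac{\kappa\, C_\rho(f_1,f_2)+O(w^{-1/16})}{pp'}\ll\frac{w^{-1/16}}{pp'}.
\]
So (\ref{cs}) is $\ll w^{1/100}(L^{-1}+w^{-1/16})^{1/2}\ll w^{-1/50}$. Letting $w\to\infty$ gives $\Lambda(f_1,\dots,f_4)=0$.

The second assertion follows from the same argument, with the uniform measure on $\cD_1$ in place of $\PP$ and with $B=\nu=1$. \qed

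\section{Mixing condition}\label{smix}

In this section we prove Proposition \ref{mix}. We may assume $|f|,|g|\le 1$. Write $\rho=a+bi\in\mathcal R$, $z=u+iv$, and
\[
L_1=au-bv,\qquad L_2=bu+av,\qquad L_3=au+bv,\qquad L_4=av-bu.
\]
Then $C_\rho(f,g)=\E_{\cD_\rho}f(L_1)g(L_2)\overline{f(L_3)g(L_4)}$.

\subsection{Uniform functions and quadratic phases}

The four forms are pairwise independent, so they form a system of complexity $2$. By the generalized von Neumann theorem \cite[Proposition 7.1]{GT10}, $C_\rho(f,g)=0$ whenever $\|f\|_{U^3(I)}=0$. This proves (a).

In case (c),
\[
C_\rho(f,g)=\E_{\cD_\rho}\,e\big(4ab(\alpha_2-\alpha_1)uv+2b\beta_2u-2b\beta_1v\big).
\]
Suppose this is non-zero. Summing over $v$ shows that, for a positive proportion of $u$, the number $4ab(\alpha_2-\alpha_1)u-2b\beta_1$ is within a bounded multiple of $1/N$ of an integer. Vinogradov's lemma gives $\alpha_1-\alpha_2\in\M_2$, and then $\beta_1\in\M_1$. By symmetry $\beta_2\in\M_1$. This proves (c).

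\subsection{Reduced brackets}

It remains to treat
\[
f(x)=e\Big(\alpha x^2+\beta x+\sum_{i<l}c_{il}\,\theta_lx\lfloor\theta_ix\rfloor\Big),
\]
which we regard as defined on all hyperintegers. Extend $(c_{il})$ to an antisymmetric matrix. Put $\theta=(\theta_1,\dots,\theta_r)$ and $\Delta_hf(x)=f(x+h)\overline{f(x)}$. As the $\theta_i$ are independent modulo $\M_1$, the points $\theta x$ are equidistributed in $\T^r$ on every interval of length comparable to $N$. Define
\[
\Xi(h)=\Big(2\alpha+\sum_{i<l}c_{il}\theta_i\theta_l\Big)h-\sum_{i,l}c_{il}\,\theta_l\{\theta_ih\}.
\]

\begin{Lemma}\label{deriv}
For every $\epsilon>0$ there is $J\in\N$ such that, for \emph{every} $h$, the function $\Delta_hf$ is within $\epsilon$ in $L^2(\mu)$ of a linear combination, with standard coefficients, of the functions $e((\Xi(h)+j\cdot\theta)x)$ with $j\in\Z^r\cap[-J,J]^r$.
\end{Lemma}

\begin{proof}
Let $t_i=\{\theta_ix\}$ and $\tau_i=\{\theta_ih\}$. Modulo $1$, and up to a term independent of $x$,
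\[
\theta_l(x+h)\lfloor\theta_i(x+h)\rfloor-\theta_lx\lfloor\theta_ix\rfloor
\equiv(\theta_i\theta_lh-\theta_l\tau_i+\theta_i\tau_l)x+\lfloor t_i+\tau_i\rfloor(t_l+\tau_l)-\tau_lt_i.
\]
So $\Delta_hf(x)$ is a unimodular constant times $e(\Xi(h)x)G_\tau(t)$, where
\[
G_\tau(t)=e\Big(\sum_{i<l}c_{il}\big(\lfloor t_i+\tau_i\rfloor(t_l+\tau_l)-\tau_lt_i\big)\Big).
\]
Each $G_\tau$ is piecewise continuous, and $\tau\mapsto G_\tau$ is continuous from $[0,1]^r$ to $L^2(\T^r)$. By compactness, the Fourier series of the $G_\tau$ converge in $L^2$ uniformly in $\tau$. The lemma now follows from the equidistribution of $\theta x$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{mix}(b)]
Put $D=a^2+b^2$ and $D'=a^2-b^2$. These are coprime because $\rho\in\mathcal R$. Each $L_i$ maps $\cD_\rho$ into $I$ and takes each value $O(N/D)$ times, while $|\cD_\rho|\asymp N^2/D$.

Translating $z$ by $\bar\rho$ fixes $L_2$, and adds $D$ to $L_1$ and $D'$ to $L_3$. The Cauchy--Schwarz inequality along the fibres of $L_2$ gives
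\[
|C_\rho(f,g)|^2\ll\E_{|h|\le2N/D}|T(h)|,\qquad
T(h)=\frac1{|\cD_\rho|}\sum_{z,\,z+h\bar\rho\,\in\,\cD_\rho}\Delta_{Dh}f(L_1)\,\overline{\Delta_{D'h}f(L_3)}\,g_h(L_4),
\]
where $|g_h|\le1$. Fix $\epsilon\in(0,1)$ and replace the two derivatives by their approximations from Lemma \ref{deriv}. By the bound on the fibres, this changes $T(h)$ by $O(\epsilon)$, uniformly in $\rho$ and $h$. What remains is a finite combination of sums of $e(\xi L_1-\xi'L_3)g_h(L_4)$ over a convex set, where
\[
\xi=\Xi(Dh)+j\cdot\theta,\qquad\xi'=\Xi(D'h)+j'\cdot\theta.
\]
Translating $z$ by $\rho$ fixes $L_4$, and adds $D'$ to $L_1$ and $D$ to $L_3$. Summing geometric progressions in this direction, we see that such a sum contributes nothing unless $D'\xi-D\xi'\in\M_1$.

Consider the integer-valued step function on $\T$ given by
\[
\Theta(t)=D\{D't\}-D'\{Dt\}=D'\lfloor Dt\rfloor-D\lfloor D't\rfloor.
\]
The part of $\Xi$ that is linear in $h$ cancels from $D'\xi-D\xi'$, leaving
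\[
D'\xi-D\xi'=\sum_l\theta_l\Big(\sum_ic_{il}\,\Theta(\theta_ih)+D'j_l-Dj'_l\Big).
\]
This lies in $\M_1$ only if the coefficient of every $\theta_l$ is zero. Fix $i_0,l$ with $c_{i_0l}\ne0$. We conclude that $T(h)\ll\epsilon$ unless $\sum_ic_{il}\Theta(\theta_ih)$ lies in a fixed set of at most $(2J+1)^2$ integers.

Since $\Theta(t)\equiv D'\lfloor Dt\rfloor\pmod D$ and $(D,D')=1$, each level set of $\Theta$ has measure at most $1/D$. The points $\theta h$ are equidistributed in $\T^r$. Integrating first in the coordinate $i_0$, we find that the exceptional $h$ have density at most $(2J+1)^2/D$. For these we use $|T(h)|\le1$. Therefore
\[
|C_\rho(f,g)|^2\ll\epsilon+J^2/|\rho|^2.
\]
As $J$ does not depend on $\rho$, the result follows on letting $|\rho|\to\infty$ and then $\epsilon\to0$.
\end{proof}

\begin{thebibliography}{GTZ11}
\bibitem[FH17]{FH} N. Frantzikinakis and B. Host, Higher order Fourier analysis of multiplicative functions and applications, \emph{J. Amer. Math. Soc.} 30 (2017), 67--157.
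\bibitem[Gre05]{Green} B. Green, Roth's theorem in the primes, \emph{Ann. of Math.} 161 (2005), 1609--1636.
\bibitem[GT08]{GT08} B. Green and T. Tao, An inverse theorem for the Gowers $U^3(G)$ norm, \emph{Proc. Edinb. Math. Soc.} 51 (2008), 73--153.
\bibitem[GT10]{GT10} B. Green and T. Tao, Linear equations in primes, \emph{Ann. of Math.} 171 (2010), 1753--1850.
\bibitem[GTZ11]{GTZ} B. Green, T. Tao and T. Ziegler, An inverse theorem for the Gowers $U^4$-norm, \emph{Glasg. Math. J.} 53 (2011), 1--50.
\bibitem[K\'at86]{Katai} I. K\'atai, A remark on a theorem of H. Daboussi, \emph{Acta Math. Hungar.} 47 (1986), 223--225.
\bibitem[Lim25]{Lim} Z. L. Lim, On the density version of quadratic Waring's problem and the quadratic Waring--Goldbach problem, arXiv:2508.14939.
\bibitem[Mal62]{Mal} A. V. Malyshev, On the representation of integers by positive quadratic forms, \emph{Trudy Mat. Inst. Steklov.} 65 (1962), 3--212.
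\bibitem[Mat12]{Mat} L. Matthiesen, Linear correlations amongst numbers represented by positive definite binary quadratic forms, \emph{Acta Arith.} 154 (2012), 235--306.
\bibitem[Sal21]{Sal} J. Salmensuu, A density version of Waring's problem, \emph{Acta Arith.} (2021); arXiv:2003.04918.
\bibitem[Zha26]{Zhao} G. Zhao, On sums of dense subsets of squares and prime squares, arXiv:2612.22497.
\end{thebibliography}
\end{document}
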